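\documentclass{amsart}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\HK{\mathrm{HK}}
\def\m{\mathfrak{m}}
\def\n{\mathfrak{n}}
\def\a{\mathfrak{a}}
\def\b{\mathfrak{b}}
\def\g{\mathfrak{g}}
\def\p{\mathfrak{p}}
\def\A{\mathbb{A}}
\def\P{\mathbb{P}}
\def\C{\mathbb{C}}
\def\O{\mathcal{O}}
\def\V{\mathcal{V}}
\def\J{\mathcal{J}}
\def\II{\mathrm{II}}
\def\e{\varepsilon}
\def\nvol{\widehat{\mathrm{vol}}}
\def\lct{\mathop{\mathrm{lct}}}

\begin{document}
\title{Singularities of large F-signature and of large volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in odd characteristic and dimension $d\ge 11$, the only singular
rings with F-signature above that of the $A_\infty$ singularity are the $A_n$
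singularities. Their F-signatures are rational and strictly decrease with $n$.
We also determine roughly the $\sqrt d$ largest normalized volumes of
$d$-dimensional complex klt singularities, and show that all singular points
attaining them are hypersurface double points. The method is to let two smooth
points collide at the singular point, together with a function which is
critical at both and whose limit is a square.
\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\m)$ be a complete local ring of dimension $d$ and characteristic
$p>0$, with algebraically closed residue field $k$. For $q=p^e$, let $a_q$ be
the largest rank of a free summand of $F^e_*R$. The {\it F-signature}
$$
s(R)=\lim_{q\to\infty} a_q/q^d
$$
was introduced by Huneke and Leuschke \cite{HL}, and exists by \cite{Tu}. It
equals $1$ when $R$ is regular, and is positive exactly when $R$ is strongly
F-regular, \cite{AL}. Singh showed that it is rational for normal semigroup
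rings, and suggested that this might hold in general, \cite{Si}. We study which
numbers close to $1$ are F-signatures, and of which rings. For $p$ odd and
$1\le n\le\infty$ set
$$
A_n^d=k[[z_1,\dots,z_d,w]]/(z_1^2+\dots+z_d^2+w^{n+1}),
\qquad\text{where } w^\infty=0.
$$

\begin{theorem}\label{main}
Let $p$ be odd and $d\ge3$. The numbers $s(A_1^d)>s(A_2^d)>\cdots$ are rational
and converge to $s(A_\infty^d)$. Suppose that $R$ is not regular.
\begin{enumerate}
\item If $R\not\cong A_1^d$, then $s(R)\le s(A_2^d)$.
\item If $d\ge11$, then $s(R)>s(A_\infty^d)$ if and only if $R\cong A_n^d$ for
some $n<\infty$.
\end{enumerate}
\end{theorem}

Thus, for $d\ge 11$, the set of F-signatures is known down to its largest
accumulation point, and in that range $s(R)$ is rational and determines $R$.

The method goes much further for the corresponding invariant in characteristic
zero. Let $x$ be a closed point of a complex $\mathbb Q$-Gorenstein klt variety
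$X$ of dimension $d$. Li's {\it normalized volume} $\nvol(x,X)$ is the infimum
of $A_X(v)^d\,\mathrm{vol}(v)$ over valuations $v$ centered at $x$, where $A_X$
is the log discrepancy, \cite{Li}. Put
$$
\theta(x,X)=\nvol(x,X)/d^d \qquad\text{and}\qquad \Theta_n=2(1-1/n)^n .
$$
The numbers $\Theta_n$ increase with $n$. The {\it corank} of a hypersurface
singularity is the corank of the quadratic part of its equation.

\begin{theorem}\label{volume}
Let $r\ge1$ and $d\ge r^2+6r$, or let $r=1$ and $d\ge4$. A singular klt point
satisfies $\theta(x,X)>\Theta_{d-r}$ if and only if it is a hypersurface
singularity of corank $i<r$. In that case $\theta(x,X)=\Theta_{d-i}$.

Hence the largest values of $\theta$ in dimension $d$ are
$1>\Theta_d>\Theta_{d-1}>\dots>\Theta_{d-r}$.
\end{theorem}

Jeffries, Nakajima, Smirnov, Watanabe, and Yoshida asked how large $s(R)$ can
be for a singular ring. They classified the toric rings with $s(R)>1/2$, and
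proved that $s(R)\le1/2$ if $R$ is not Gorenstein, \cite{JNSWY}. Their
Conjecture 2.10 is the inequality $s(R)\le s(A_1^d)$. We need this inequality as
an induction hypothesis, so a proof for odd $p$ is included; our concern is with
what lies below it. Among complete intersections, the extremal role of $A_1^d$
for Hilbert-Kunz multiplicity is due to Enescu and Shimomoto \cite{ES} and
Castillo-Rey \cite{CR1}, who argue by deforming the equations. Limits of the
F-signatures of simple singularities as $p\to\infty$ are computed in \cite{CR2}.

The bound $\theta\le\Theta_d$ for singular points was conjectured by Spotti and
Sun \cite{SS}. It was proved for threefolds in \cite{LX}, for complete
intersections in \cite{Liu2}, and in general, with its equality case, in the
recent preprint \cite{OA}. That work, whose \S1.1 also describes Liu's finer
classification for threefolds, is the closest predecessor of Theorem
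\ref{volume}. We do not use it. The idea of bounding a volume by moving one
smooth point into the singular point comes from \cite{LX} and \cite{BL}.

We do not treat $p=2$, and we do not know whether Theorem \ref{main}\,(2) holds
for $3\le d\le10$.

\section{Double points}

In this section $p$ is odd. Let $f$ lie in the maximal ideal $\m$ of
$S=k[[z_1,\dots,z_n]]$. The {\it blocks} of $f$ are the sizes of the Jordan
blocks of multiplication by $f$ on $S/\m^{[q]}$. The function
$$
\varphi_f(t)=\lim_{q\to\infty} q^{-n}\,
\ell\big(S/(\m^{[q]},f^{\lceil tq\rceil})\big), \qquad 0\le t\le1,
$$
is continuous and concave, with slope $e_{\HK}(f):=e_{\HK}(S/f)$ at $0$,
\cite{BST}. If $f$ has order two, then $s(S/f)=2-e_{\HK}(f)$, \cite{HL}. The
calculations below are in the style of Han and Monsky \cite{HM}.

If $g$ involves a disjoint set of variables, then the colength of $f+g$ modulo
$q$\,th powers of all variables is $\sum_b \ell(S/(\m^{[q]},f^b))$, summed over
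the blocks $b$ of $g$. Now $w^N$ has $N$ blocks of size $q/N+O(1)$, while $uv$
has one block of size $q$ and two of each smaller size. Therefore
\begin{equation}\label{sum}
e_{\HK}(f+w^N)=N\varphi_f(1/N) \qquad\text{and}\qquad
e_{\HK}(f+uv)=2\int_0^1\varphi_f .
\end{equation}
Let $Q_n=z_1^2+\dots+z_n^2$, and set $\e_n(t)=\varphi_{Q_n}(t)-t$ and
$\mu_n=e_{\HK}(Q_n)-1$. Then
\begin{equation}\label{mu}
\mu_n=\e_n'(0)=1-s(A_\infty^n),\qquad \mu_{n+1}=2\e_n(1/2),\qquad
\mu_{n+2}=2\int_0^1\e_n .
\end{equation}
We also have $\e_n(t)=\e_n(1-t)$, a case of the reflection formula of
\cite{CR2}. To see this, note that the Heller shift over the Hopf algebra
$k[T]/(T^q)$ exchanges blocks of sizes $b$ and $q-b$. It commutes with tensor
products up to free summands, and it preserves the blocks $(q\pm1)/2$ of $z^2$.
So $Q_n$ has equally many blocks of sizes $b$ and $q-b$ for $0<b<q$, which gives
the symmetry.

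\begin{lemma}\label{shape}
For $n\ge2$ and $0\le u\le1/2$, we have $\e_n(1/2-u)\ge(1-6u^2)\,\e_n(1/2)$.
\end{lemma}

\begin{proof}
Let $l\le a$. The Hilbert function of $k[X,Y]/(X^a,(X+Y)^l)$ is the sum of the
indicator functions of concentric intervals of lengths
$\sigma=a-l+1,a-l+3,\dots,a+l-1$. Comparing dimensions degree by degree, the
cokernel of $Y^b$ on this ring has length at least $\sum_\sigma\min(b,\sigma)$.
Sum over $a=(q\pm1)/2$ and over the blocks $b$ of $Q_n$, and let $l/q\to c$.
This gives, for $n\ge1$,
\begin{equation}\label{conv}
\e_{n+1}(c)\ge\int_{1/2-c}^{1/2+c}\e_n \qquad\text{for } 0\le c\le1/2 .
\end{equation}

The lemma holds for $n=2$, since $\e_2(t)=t(1-t)$. Let $n\ge3$ and
$M=\e_n(1/2)$, so that $M=\int_0^1\e_{n-1}$ by \eqref{mu}. Concavity gives
$\e_{n-2}(t)\ge\mu_{n-1}\min(t,1-t)$. Hence $\e_{n-1}(t)\ge\mu_{n-1}t(1-t)$ by
\eqref{conv}, and so $M\ge\mu_{n-1}/6$. Since $\e_{n-1}(t)\le\mu_{n-1}t$,
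another use of \eqref{conv} yields
$\e_n(1/2-u)\ge M-\mu_{n-1}u^2\ge M(1-6u^2)$.
\end{proof}

\begin{lemma}\label{double}
Let $d\ge2$, and let $B$ be a $d$-dimensional hypersurface singularity.
\begin{enumerate}
\item The numbers $s(A_n^d)$ are rational and strictly decrease to
$s(A_\infty^d)$.
\item We have $s(B)\le s(A_1^d)$. If $B$ has corank at least $1$, then
$s(B)\le s(A_2^d)$.
\item If $d\ge3$ and $B$ has corank at least $2$, then $s(B)<s(A_\infty^d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Rationality is proved in \cite{HM}. By \eqref{sum} we have
$1-s(A_{N-1}^d)=N\e_d(1/N)$, which is nondecreasing in $N$ with limit $\mu_d$.
If two consecutive terms were equal, then $\e_d$ would be linear on $[0,1/N]$,
and they would equal $\mu_d$. So it suffices to show that
$e_{\HK}(Q_d+w^N)<e_{\HK}(Q_d)$.

For $d=2$ this reads $2-1/N<2$. For $d\ge3$ we have
$\varphi_{Q_{d-2}+w^N}\le\varphi_{Q_{d-2}}$ by semicontinuity of rank, and by
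\eqref{sum} we need only see that the two functions differ. For $d\ge4$ their
slopes at $0$ differ, by induction. For $d=3$, take $q>N$ and $a=(q+1)/2$. Then
$(z^2+w^N)^a$ contains the term $az^{q-1}w^N$, so it is not in $\m^{[q]}$. By
flatness of Frobenius, $\varphi_{z^2+w^N}(a/q)<1=\varphi_{z^2}(a/q)$.

(2) If $B=S/F$, then $a_q$ is the rank of $F^{q-1}$ on $S/\m^{[q]}$. So $s(B)$
does not decrease when $F$ is replaced by $F+\lambda F'$, with $\lambda$
transcendental. Take $F'=Q_{d+1}$ for the first assertion. For the second,
choose coordinates in which the quadratic part of $F$ omits $w$, and take
$F'=Q_d+w^3$. In both cases the splitting lemma identifies the new ring.

(3) In the same way we may assume that $F=Q_{d-1}+f(y,w)$ with $f\in(y,w)^3$.
On $k[[y,w]]/(y^q,w^q)$, multiplication by $f^b$ raises orders by at least $3b$.
Splitting the source at order $q-3b/2$ shows that its rank is at most
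$\max(q-3b/2,0)^2+O(q)$. Its cokernel thus has length at least
$\frac92q^2\int_0^{2/3}\min(b/q,t)\,dt-O(q)$. Summing over the $O(q^{d-2})$
blocks of $Q_{d-1}$, we obtain
$$
1-s(B)=e_{\HK}(F)-1\ge\frac92\int_0^{2/3}\e_{d-1}.
$$
Let $M=\e_{d-1}(1/2)=\mu_d/2$, which is positive. By Lemma \ref{shape},
$\int_{1/3}^{2/3}\e_{d-1}\ge\frac{34}{108}M$ and $\e_{d-1}(1/3)\ge\frac56M$.
Concavity then gives $\int_0^{1/3}\e_{d-1}\ge\frac{15}{108}M$. Consequently
$1-s(B)\ge\frac{49}{48}\mu_d>\mu_d$.
\end{proof}

\section{Collisions}

In this section and the next, $k$ is algebraically closed of characteristic
other than $2$. Let $X\subseteq\A^n$ be a normal Cohen-Macaulay variety of
dimension $d$. Let $x$ be the origin, and let $C\subseteq\A^n$ be the tangent
cone of $X$ at $x$, with its scheme structure. The corank of a function at a
critical point is the corank of its Hessian.

An {\it $r$-collision} at $x$ consists of a smooth pointed curve $(T,0)$,
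morphisms $P_1,P_2:T\to X$ sending $0$ to $x$, and a regular function $G$ on
$X\times T$, subject to two conditions.
\begin{enumerate}
\item[(a)] Over the generic point of $T$, the $P_i$ are distinct smooth points
of $X$. At each of them $G$ vanishes to order at least two and has corank at
least $r$.
\item[(b)] Let $Z\subset X\times T$ be the reduced union of the two graphs, and
let $I_0$ be the ideal of its fiber over $0$, which has colength two. Then
$G|_{X\times0}=h^2$ for some $h\in\m_x\setminus I_0$.
\end{enumerate}

We construct collisions by magnifying $X$. Let $K\supset k$ be an algebraically
closed valued field, with valuation ring $(V,\n,\kappa)$ containing $k$; the
rank is arbitrary. For a variety $X'\subseteq\A^n_K$, a point $P\in K^n$, and
$\delta\in K^*$, let $X'_{P,\delta}\subseteq\A^n_\kappa$ be the special fiber of
the closure of $\delta^{-1}(X'-P)$ in $\A^n_V$. This closure is flat and finitely
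presented. The scheme $X'_{P,\delta}$ is equidimensional, its formation commutes
with extension of valued fields, and each of its $\kappa$-points lifts to a
$V$-point.

A {\it secant} of a subscheme of affine space consists of smooth points
$a_1,a_2$ and linear forms $\lambda_1,\lambda_2$ such that $\lambda_i$ vanishes
on the tangent space $T_i$ at $a_i$, and
$$
\lambda_1(v)=1,\quad\lambda_2(v)=-1, \qquad\text{where } v=a_2-a_1 .
$$
Such forms exist whenever $v\notin T_1\cup T_2$. Put $n_i(z)=\lambda_i(z-a_i)$
and
$$
g=(n_1-n_2)^2-2(n_1+n_2)+1=(n_2-1)^2-2n_1(n_2+1)+n_1^2 .
$$
On the subscheme, $g$ vanishes to order two at $a_1$, with quadratic part
\begin{equation}\label{hess}
\lambda_2^2-4\,(\text{quadratic part of } n_1).
\end{equation}
The same holds at $a_2$ with the indices exchanged.

\begin{lemma}\label{secant}
Let $P\in\n^n$ and $0\ne\delta\in\n$, and suppose that $X_{P,\delta}$ has a
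secant. Then there is an $r$-collision at $x$ in each of the following cases.
\begin{enumerate}
\item $X_{P,\delta}$ is invariant under translation by a closed subgroup of
dimension at least $2r$.
\item $K=\overline{k((t))}$, $P=0$, and $\delta=t$, so that $X_{P,\delta}=C$;
and $g$ has corank at least $r$ at both points.
\end{enumerate}
\end{lemma}

\begin{proof}
By smoothness the secant lifts to $V$, and in case (2) to $k[[t]]$. We keep the
same notation for the lift. Choose a linear map $\pi:V^n\to V^d$ with $\pi(v)=0$
whose reduction is bijective on both tangent spaces. It provides coordinates at
both points. Let $H_1,H_2$ be the matrices over $V$ of the quadratic parts of $g$
in these coordinates.

We claim that there are symmetric matrices $E_1,E_2$ with entries in $\n$ such
that $E_1\equiv E_2\pmod\delta$ and $H_i+E_i$ has corank at least $r$. In case
(2), take $E_i=H_i|_{t=0}-H_i$.

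In case (1), let $U$ be the tangent space of the reduced subgroup. It lies in
both tangent spaces, so the $\lambda_i$ vanish on it. The tangent space of
$X_{P,\delta}$ is constant along the orbit of $a_i$, so $n_i$ is critical all
along that orbit. By \eqref{hess}, $\pi(U)$ lies in the radical of both $H_i$
modulo $\n$. Lift $2r$ independent vectors of $\pi(U)$ to $V^d$, and diagonalize
$H_1-H_2$ on the summand they span. This gives a basis $e_1,\dots,e_d$ of $V^d$
in which the first $2r$ vectors are orthogonal for $H_1-H_2$. Define $E$ by
$$
E(e_j,\cdot)=-H_1(e_j,\cdot)\ \ (j\le r),\qquad
E(e_j,\cdot)=-H_2(e_j,\cdot)\ \ (r<j\le2r),
$$
and $E(e_j,e_l)=0$ for $j,l>2r$. Orthogonality makes $E$ symmetric, and
$E_1=E_2=E$ proves the claim.

Now put $P_i=P+\delta a_i$ and $N_i(z)=\lambda_i(z-P_i)$. Let $Q_+$ and $Q_-$ be
the quadratic forms in $\pi(z-P_1)$ with matrices $(E_1+E_2)/2$ and
$(E_2-E_1)/4\delta$, and set
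$$
h=N_1-N_2+Q_-,\qquad G=h^2-2\delta(N_1+N_2)+\delta^2+Q_+ .
$$
Without the terms $Q_\pm$, this is $\delta^2g((z-P)/\delta)$. The function
$N_1-N_2$ has the values $-\delta,\delta$ at $P_1,P_2$. So $G$ vanishes to order
two at $P_i$, with quadratic part $H_i+E_i$. Modulo $\n$ we have $P_i=0$,
$G=h^2$, $h(0)=0$, and $dh_0(v)=2$.

All these data are defined over a finitely generated $k$-algebra $A\subset V$.
Choose a closed point of $\mathrm{Spec}\,A/(\n\cap A)$. Through it choose a curve
in $\mathrm{Spec}\,A$ meeting the open set where $\delta\ne0$ and both $P_i$ are
smooth points, and let $T$ be its normalization. Then (a) holds. So does (b),
because $I_0=\{f\in\m_x: df(v)=0\}$.
\end{proof}

Wild ramification prevents us from simply differentiating along the singular
locus of $C$. The next proof uses a group of translations instead; a similar
group appears in ramification theory, see \cite{Sa}.

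\begin{lemma}\label{singular}
If the singular locus of $C$ has dimension at least $2r$, then there is an
$r$-collision at $x$.
\end{lemma}

\begin{proof}
Let $W$ be a component of the singular locus of dimension at least $2r$, and let
$\xi\in W$ be a general closed point. Let $C_1$ be the tangent cone of $C$ at
$\xi$. By normal flatness, $C_1$ is invariant under translation by $T_\xi W$,
\cite[Theorem 3.2]{CJS}.

The degree of $C_1$ is at least two. Otherwise the total space of the
degeneration of $X$ to $C$ would have multiplicity one at $\xi$, and so would be
regular by Nagata's criterion. Then $C$ would be Cohen-Macaulay of multiplicity
one at $\xi$, hence regular there.

Let $K_0$ be the algebraic closure of $k(t,\tau)$, with a rank two valuation such
that $|t|<|\tau|^N<1$ for all $N\ge1$. Then $C_1=X_{t\xi,t\tau}$.

Suppose that $C_1$ is generically reduced. It then has a nonlinear component, or
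else two linear components. Two general points of the former, or a general point
on each of the latter, satisfy $v\notin T_1\cup T_2$. So Lemma
\ref{secant}\,(1) applies.

Suppose now that $C_1$ is not reduced along some component. Put
$X'=(t\tau)^{-1}(X-t\xi)$. Number the coordinates so that $z_1,\dots,z_d$ are
algebraically independent on this component. Let $K$ be the algebraic closure of
$K_0(z_1,\dots,z_d)$, with an extension of the Gauss valuation. It has the same
value group as $K_0$. Choose a $\kappa$-point $\zeta$ of the component which is
generic over $k$, and let $\Sigma$ be the set of points of $X'(V)$ reducing to
$\zeta$.

Each $P\in\Sigma$ is a generic point of $X'$ over $K_0$. It induces a valuation
on $K_0(X')$ extending the Gauss valuation, and an embedding of the residue field
of that valuation in $\kappa$. Call this pair the {\it type} of $P$. There are
finitely many types. For $\delta\in K_0^*$, the scheme $X'_{P,\delta}$ depends
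only on $\delta$ and the type of $P$.

There is a linear projection $\pi:\A^n\to\A^d$, over the valuation ring of $K_0$,
which is generically \'etale on $X'$ and finite on every $X'_{P,\delta}$ with
$P\in\Sigma$. To find it, take a nonzero $F$ over $K_0$ vanishing on $X'$, and
write $F(P+z)=\sum F_i(z)$ with $F_i$ homogeneous of degree $i$. As there are
finitely many types, a general integral vector $w$ over $K_0$ has the property
that $|F_i(w)|$ is the largest absolute value of a coefficient of $F_i$, for all
$i$ and $P$. For every $\delta$, the normalized reduction of $F(P+\delta z)$ is
then nonconstant, with top form not vanishing at $\overline w$. So projection
along $w$ is finite on $X'_{P,\delta}$, and it is generically unramified on $X'$
for general $w$. Repeat with the image of $X'$.

Fix $P\in\Sigma$. The fiber $\Phi$ of $\pi|_{X'}$ through $P$ is \'etale. Let $a$
be a point of $X'_{P,\delta}$ over $0$. The henselization at $a$ of the closure
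of $\delta^{-1}(X'-P)$ is finite and torsion-free over the henselization of
$\A^d_V$, which is a normal domain. Its rank is the number of points of
$\delta^{-1}(\Phi-P)$ that reduce to $a$. Hence $\pi$ is \'etale at $a$ if and
only if this number is one.

Since $C_1$ is singular at $\zeta$, the case $\delta=1$ shows that
$\Phi\cap\Sigma$ has at least two points. Let $P_1,P_2$ be a closest pair among
them, and write $P_2-P_1=\delta v$ with $\delta\in K_0$ and $|v|=1$. Then
$|\delta|<1$. By minimality, $\pi$ is \'etale on $X'_{P_1,\delta}$ at $0$ and at
$\overline v$. As $\pi(v)=0$, these two points give a secant.

Finally, every point $b$ of $X'_{P_1,\delta}$ lifts to a point $P'\in\Sigma$, and
$X'_{P',\delta}=X'_{P_1,\delta}-b$. There are finitely many types, so these
translates are finite in number. Therefore the group of translations preserving
$X'_{P_1,\delta}$ has dimension $d\ge2r$. Since $X'_{P_1,\delta}$ is itself a
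magnification of $X$, Lemma \ref{secant}\,(1) applies.
\end{proof}

\section{Tangent hyperplanes}

Let $Y=\P(C)$, of dimension $m=d-1$, and let $Y^\circ$ be its smooth locus. Let
$\P^N$ be the span of $Y_{\mathrm{red}}$, and set $c=N-m$. A {\it tangent pair}
$(P,H)$ is a point $P\in Y^\circ$ together with a hyperplane $H\subset\P^N$
tangent to $Y$ at $P$. Its corank is that of a local equation of $H\cap Y$ at
$P$. Two pairs are {\it independent} if $P_1\notin H_2$ and $P_2\notin H_1$.

\begin{lemma}\label{cone}
Let $r\ge1$ and $d\ge2r+1$. Suppose that $X$ has embedding dimension at least
$d+2$ at $x$, and that there is no $r$-collision at $x$.
\begin{enumerate}
\item $Y$ is irreducible, and $\dim(Y\setminus Y^\circ)\le2r-2$.
\item No two tangent pairs of corank at least $r$ are independent. At a general
point of $Y$, every tangent pair has corank less than $r$.
\item We have $2\le c\le r(r+1)/2$.
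\end{enumerate}
\end{lemma}

\begin{proof}
(1) The bound on the dimension is Lemma \ref{singular}. Hence $d-2$ general
linear forms cut $Y$ in a smooth curve $\Gamma$. They cut $X$ in a Cohen-Macaulay
surface whose blow-up at $x$ has exceptional curve $\Gamma$ and is smooth along
it. This surface is therefore normal at $x$, and $\Gamma$ is connected by
Zariski's theorem. So $Y$ is irreducible.

(2) Take two independent pairs of corank at least $r$. Choose points $a_i\in C$
over $P_i$, and equations $\lambda_i$ of $H_i$ with
$\lambda_1(a_2)=\lambda_2(a_1)=1$. This is a secant of $C$. Near $a_1$, the cone
is the product of $Y$ and a line with coordinate $\lambda_2$. So \eqref{hess}
shows that $g$ has at $a_1$ the corank of $(P_1,H_1)$, and likewise at $a_2$.
Lemma \ref{secant}\,(2) now gives an $r$-collision, a contradiction. The second
assertion follows, because two general members of an irreducible family of pairs
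dominating $Y$ are independent.

(3) The quadratic forms of corank at least $r$ form a cone of codimension
$r(r+1)/2$, and the linear forms tangent at a given point form a vector space of
dimension $c$. So $c\le r(r+1)/2$ by (2).

If $c\le1$, then $C_{\mathrm{red}}$ is a linear space or a hypersurface in one.
It is smooth in codimension one, hence normal. Since $C$ is generically reduced,
Hironaka's lemma \cite[III.9.12]{Ha}, applied to the degeneration of $X$ to $C$,
shows that $C$ is reduced. Then the embedding dimension of $X$ at $x$ is at most
$d+1$, contrary to assumption.
\end{proof}

\begin{lemma}\label{two}
Suppose that $X$ has embedding dimension at least $d+2$ at $x$. If $d\ge3$, there
is a $1$-collision at $x$. If $d\ge11$ and $X$ is Gorenstein at $x$, there is a
$2$-collision.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{cone}\,(3). Suppose that the second
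fails. Then $c$ is $2$ or $3$, and a general linear section $Y'$ of $Y$ of
codimension three is smooth and nondegenerate, of dimension $m-3\ge7$. Let
$e\ge3$ be the degree of $Y$, and let $L$ be the hyperplane class.

The blow-up of $X$ at $x$ is smooth along $Y^\circ$. As $X$ is Gorenstein, the
canonical divisor of the blow-up is a multiple of $Y$ there. By adjunction,
$K_{Y^\circ}$ is a multiple of $L$. So the globally generated bundle
$\V=N_{Y^\circ/\P^N}(-1)$ has $c_1(\V)=jL$ for some integer $j$. A general curve
section has canonical degree $(j-2)e\ge-2$, and thus $j\ge2$.

The tangent pairs form the bundle of lines in $\V^*$. Let $\eta$ be its
tautological class, which is pulled back from the dual projective space. The
Hessians give a quadratic form on $\mathcal T=T_{Y^\circ}(-1)$ with values in
$\O(\eta-L)$. Set $w=(\eta-L)/2$, and let $p_i$ be the power sums of the Chern
roots of the formal bundle $\mathcal T^*\otimes\O(w)$. By \cite{HT,Fu}, the locus
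$\Sigma$ of pairs of corank at least two supports the class
$4(c_1c_2-c_3)=\frac43(p_1^3-p_3)$ of this bundle.

Restrict to a general linear section of $Y$ of dimension $4-c$. Since
$\O(-1)+\mathcal T+\V$ is trivial in K-theory, we have there
$$
p_1=mw+(j-1)L,\qquad
p_3=mw^3+3(j-1)w^2L-3w\big((j^2+1)L^2-2c_2(\V)\big).
$$
We claim that $p_1^3-p_3$ has nonzero degree.

If $c=3$, then $\eta^3=je$, $\eta^2L=e$, and $L^2=0$. Hence
$$
\tfrac8e(p_1^3-p_3)=(m^2-1)\big((m+6)j-3m-6\big).
$$
This vanishes only if $j=3-12/(m+6)$, which is impossible for $m\ge10$.

If $c=2$, the self-intersection formula on $Y'$ gives $c_2(\V)=zL^2$, where
$z=e-j-1$. Then $\eta^3=(j^2-z)e$, $\eta^2L=je$, and $\eta L^2=e$. Hence
\begin{multline*}
\tfrac8e(p_1^3-p_3)=(m^3-m)(j^2-3j+3-z)+6(m^2-1)(j-1)(j-2)\\
+12m(j-1)^2+12(j^2+1-2z).
\end{multline*}
Since $\eta$ is nef, the third and fourth Segre numbers on $Y'$ are nonnegative:
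$$
j^3-2jz\ge0 \qquad\text{and}\qquad j^4-3j^2z+z^2\ge0 .
$$
Thus $z\le\frac12(3-\sqrt5)j^2<0.39j^2$. As $z$ is an integer, this implies
$z\le j^2-3j+3$. So all four terms are nonnegative and the last is positive,
which proves the claim.

It follows that some component $\Sigma_0$ of $\Sigma$ has an image $Y_0\subset Y$
of dimension at least $m-(4-c)=N-4$. By Lemma \ref{cone}\,(2), two general
members of $\Sigma_0$ are not independent. So every hyperplane occurring in
$\Sigma_0$ contains $Y_0$. Such hyperplanes form a projective space of dimension
at most three, so one of them is tangent to $Y$ along a set of dimension at least
$N-7$. It is then tangent to $Y'$ along a set of dimension at least $N-10\ge c$.
But by Zak's theorem on tangencies \cite[Chapter I]{Za}, valid in every
characteristic, a hyperplane is tangent to a smooth nondegenerate variety of
codimension $c$ along a set of dimension at most $c-1$.
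\end{proof}

\section{The F-signature}

\begin{lemma}\label{compare}
Let $p$ be odd, and let $R=\widehat\O_{X,x}$ be Gorenstein. If there is an
$r$-collision at $x$, then
$$
s(R)\le\tfrac12\big(s(B_1)+s(B_2)\big)
$$
for some $d$-dimensional hypersurface singularities $B_1,B_2$ of corank at least
$r$.
\end{lemma}

\begin{proof}
Complete $X\times T$ at $(x,0)$ to obtain $R[[t]]$, and let $I$ be the ideal of
$Z$. Let $K=\overline{k((t))}$. Choose $d$ general $k$-linear combinations
$f_1,\dots,f_d$ of generators of $I$. They generate a parameter ideal $J$ modulo
$t$, and they generate the maximal ideal of $X_K$ at each $P_i$. The rings
$$
D_q=R[[t]]/(f_1^q,\dots,f_d^q)
$$
are finite and free over $k[[t]]$.

Since $D_1$ is Gorenstein, the annihilator of $I$ in $D_1$ is the $k[[t]]$-dual
of $D_1/I$, and is a $k[[t]]$-summand of rank two. Its reduction is therefore the
annihilator of $I_0$ in $R/J$, which is isomorphic to $R/I_0$. Choose
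$b\in R[[t]]$ with $bI\subseteq(f_1,\dots,f_d)$ whose reduction $b_0$ generates
this annihilator. Then $u=hb_0$ generates the socle of $R/J$.

By \cite{HL}, $a_q$ is the rank of multiplication by $u^q$ on $R/J^{[q]}$. Now
$u^q$ is a multiple of the reduction of $G^{(q-1)/2}b^q$. So $a_q$ is at most the
rank of $G^{(q-1)/2}b^q$ on $D_q\otimes K$.

This ring is a product of local rings, and $b^q$ vanishes in every factor except
those at $P_1$ and $P_2$. These two factors are copies of
$K[[z_1,\dots,z_d]]/(z_1^q,\dots,z_d^q)$. Writing $g_i$ for the expansion of $G$
at $P_i$, we conclude that
$$
s(R)\le\big(1-\varphi_{g_1}(1/2)\big)+\big(1-\varphi_{g_2}(1/2)\big).
$$
By \eqref{sum}, the ring $B_i=K[[z,w]]/(g_i+w^2)$ has F-signature
$2-2\varphi_{g_i}(1/2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The assertions about the rings $A_n^d$ are Lemma \ref{double}\,(1). We prove (1)
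and (2) by induction on $d$, and may assume that $R$ is strongly F-regular.

Note that (1) implies $s(R)\le s(A_1^d)$ for every singular $R$. This inequality
also holds for $d=2$, where $s(A_1^2)=1/2$. Indeed, an F-regular Gorenstein
surface singularity is a hypersurface, and non-Gorenstein rings have F-signature
at most $1/2$ by \cite[Proposition 4.1]{JNSWY}. Adjoining variables and using
Lemma \ref{double}\,(2), we also have
$$
1/2\le s(A_1^{d'})\le s(A_1^{d-1})=s(A_\infty^d)
\qquad\text{for}\quad 2\le d'<d .
$$
In particular $s(R)\le s(A_\infty^d)$ if $R$ is not Gorenstein.

Suppose that $R_\p$ is singular for some prime $\p\ne\m$, necessarily of height
$d'\ge2$. Then $s(R)\le s(R_\p)$ by \cite[Proposition 1.3]{AL}. Completing
$R_\p$ and passing to the algebraic closure of its residue field preserves the
F-signature, \cite[Theorem 5.6]{Ya}. By induction,
$s(R)\le s(A_1^{d'})\le s(A_\infty^d)$.

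If $R$ is a hypersurface of corank at most one, the splitting lemma shows that
$R\cong A_n^d$ for some $n\le\infty$. Hypersurfaces of larger corank are covered
by Lemma \ref{double}\,(3).

It remains to treat a Gorenstein isolated singularity which is not a
hypersurface. By \cite[Theorem 3.8]{Ar}, we have $R\cong\widehat\O_{X,x}$ for a
variety $X$ as above. Lemmas \ref{two}, \ref{compare}, and \ref{double} give
$s(R)\le s(A_2^d)$, and also $s(R)<s(A_\infty^d)$ if $d\ge11$.
\end{proof}

\section{The normalized volume}

From now on $k=\C$ and $X$ is klt, hence normal and Cohen-Macaulay. We write $\J$
for multiplier ideals, and use a subscript $0$ for the restriction of an ideal
from $X\times T$ to $X\times0$.

\begin{lemma}\label{mult}
Let $I$ be an ideal on $X\times T$, and let $(\b_l)_{l\ge1}$ be a graded sequence
of ideals. Suppose that they define subschemes which are finite and flat over
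$T$, with special fibers supported at $x$, and that $\b_l$ has degree
$\nu l^d/d!+o(l^d)$ over $T$. Let $\g$ be an ideal and let $\alpha,\gamma>0$.
Assume that:
\begin{enumerate}
\item $\J(\g^\alpha\b_l^{\gamma/l})\subseteq I$ on the generic fiber, for all
$l$;
\item some function $y\notin I_0$ satisfies $v(y)\ge\alpha\,v(\g_0)$ for every
divisorial valuation $v$ over $X$.
\end{enumerate}
Then $\nvol(x,X)\le\nu\gamma^d$.
\end{lemma}

\begin{proof}
By flatness, the inclusion in (1) holds on $X\times T$. Put $\a_l=(\b_l)_0$. By
(2) and the restriction theorem \cite[\S9.5]{La},
$$
y\,\J(X,\a_l^{\gamma/l})\subseteq\J(X,\g_0^\alpha\a_l^{\gamma/l})\subseteq I_0 .
$$
So $\J(X,\a_l^{\gamma/l})$ is a proper ideal at $x$, that is,
$l\lct(\a_l)\le\gamma$. The graded sequence $\a_\bullet$ has multiplicity $\nu$,
and $\nvol(x,X)\le\lct(\a_\bullet)^d\,\mathrm{mult}(\a_\bullet)$ by
\cite[Theorem 27]{Liu1}.
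\end{proof}

\begin{lemma}\label{theta}
Let $r\ge0$ and $d-r\ge3$. If there is an $r$-collision at $x$, or if $x$ is a
hypersurface singularity of corank at least $r$, then
$\theta(x,X)\le\Theta_{d-r}$. Equality holds for hypersurface singularities of
corank exactly $r$.
\end{lemma}

\begin{proof}
Put $a=1-1/(d-r)\ge2/3$. Given a collision, choose coordinates at $P_i$ over
$\C(T)$ such that the quadratic part of $G$ omits $r$ of them. Let $v_i$ be the
monomial valuation with weight $a$ on those $r$ coordinates and weight $1$ on the
others. Then $v_i(G)\ge2$, and $v_i$ has volume $a^{-r}$ and log discrepancy
$d-r+ra=ad+1$.

Apply Lemma \ref{mult} with $I$ the ideal of $Z$, with
$\b_l=\{f:v_1(f),v_2(f)\ge l\}$, and with
$$
\g=(G),\qquad \alpha=1/2,\qquad \gamma=ad,\qquad y=h .
$$
An element $f$ of the multiplier ideal satisfies $v_i(f)+ad+1>1+\gamma$, and so
vanishes at both $P_i$. Hence $\nvol(x,X)\le2a^{-r}(ad)^d=\Theta_{d-r}\,d^d$.

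For a hypersurface, lower semicontinuity \cite{BL} lets us assume that the corank
is exactly $r$. Give weight $a$ to $r$ variables omitted by the quadratic part,
and weight $1$ to the others. The initial form of the equation is irreducible of
weight two. We thus obtain a valuation with log discrepancy $ad$ and volume
$2a^{-r}$, which gives the same bound.

The tangent cone of this hypersurface is the product of $\C^r$ and an ordinary
double point of dimension $d-r$. The product carries a Ricci-flat K\"ahler cone
metric, so its invariant $\theta$ is its volume density $\Theta_{d-r}$, see
\cite{LiX}. Semicontinuity gives the reverse inequality.
\end{proof}

\begin{lemma}\label{plane}
Let $\Lambda\subset\P^N$ be a linear space of dimension $l\in\{1,2\}$ meeting $Y$
in a finite set. Suppose that $\Lambda\cap Y^\circ$ contains a local complete
intersection scheme $W$ of length $l+2$ which spans $\Lambda$. Then
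$\nvol(x,X)\le(l+2)(d-2)^d$.
\end{lemma}

\begin{proof}
Choose a linear form that vanishes at no point of $\Lambda\cap Y$, and set it
equal to $1$. This identifies $W$ with a subscheme of the smooth locus of $C$,
lying in an affine space $\{z=z^0\}$. Here $(h_1,\dots,h_l,z)$ are suitable
linear coordinates on $\A^n$, and the forms $z_j$ have no common zero on $C$
other than $0$. The ring $\O_W$ has a basis $1,h_1,\dots,h_l,y$, where $y$ is a
quadratic form in the $h_i$.

The family $t^{-1}X$ with special fiber $C$ is smooth along $W$. Lift $d$ local
equations of $W$ at each of its points. Over an \'etale neighborhood $T$ of
$t=0$, we obtain a finite flat family of local complete intersections, whose
coordinate ring $B$ has basis $1,h_i,y$.

Let $I$ be the ideal of the image of this family in $X\times T$ under
multiplication by $t$. The coordinate ring of the image is the subalgebra of $B$
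generated by the $th_i$ and $tz_j$. Since $z_j-z_j^0\in tB$, this subalgebra has
basis $1,th_i,t^2y$. It follows that $y\notin I_0$, and that for each $j$ the
ideal $I_0$ contains an element of $z_j+\C y$. Consequently $I_0$ is a reduction
of $\m_x$.

Apply Lemma \ref{mult} with $\g=I$, $\alpha=2$, and $\gamma=d-2$. For the graded
sequence, take the contractions of the powers of $I$ from the generic fiber, so
that $\nu=l+2$. Condition (1) is Skoda's theorem $\J(I^d)\subseteq I$,
\cite[\S9.6]{La}. Condition (2) holds because $y\in\m_x^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
Lemma \ref{theta} settles the case of hypersurfaces. Suppose that $x$ is not a
hypersurface singularity and that $\theta(x,X)>\Theta_{d-r}$. Then there is no
$r$-collision. For $r=1$ this contradicts Lemma \ref{two}, so assume that
$d\ge r^2+6r$. We use the conclusions of Lemma \ref{cone}.

Let $P\in Y$ be general, and let $\II$ be the second fundamental form at $P$. For
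each nonzero conormal vector $\lambda$, the quadratic form $\lambda\circ\II$ has
rank at least
$$
m-r+1>2(c+2r-1).
$$
So it does not vanish on any subspace of $T_PY$ of codimension at most $c+2r-1$.

Choose a linear space $\Lambda_0\ni P$ of codimension $2r-1$ which misses
$Y\setminus Y^\circ$. Choose $w_1\in T_PY$, tangent to $\Lambda_0$, with
$\II(w_1,w_1)\ne0$. Since $c\ge2$, some $\lambda\ne0$ kills $\II(w_1,w_1)$. The
vectors $w\in T_PY$ tangent to $\Lambda_0$ with $\II(w_1,w)=0$ form a subspace of
codimension at most $c+2r-1$. It therefore contains a vector $w_2$ with
$\lambda(\II(w_2,w_2))\ne0$.

Let $\Pi\subset\Lambda_0$ be the plane through $P$ in the directions $w_1,w_2$,
with corresponding coordinates $h_1,h_2$. The quadratic parts of the equations of
$Y\cap\Pi$ at $P$ span $\langle h_1^2,h_2^2\rangle$. Hence, at $P$, the scheme
$Y\cap\Pi$ is defined by $(h_1^2,h_2^2)$.

If $Y\cap\Pi$ is finite, then Lemma \ref{plane} applies with $l=2$. Otherwise
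$Y\cap\Pi$ contains a curve not passing through $P$. A general line of $\Pi$
through $P$ is then tangent to $Y$ at $P$ and meets $Y^\circ$ again, so Lemma
\ref{plane} applies with $l=1$. In either case
$$
\theta(x,X)\le4(1-2/d)^d<4\exp(-2)<16/27=\Theta_3\le\Theta_{d-r},
$$
a contradiction.
\end{proof}

\section{Examples}

\begin{example}
Let $X$ be the quadric cone $w^2=Q_d(z)$. Take $P_\pm=(tz^0,\pm t)$ with
$Q_d(z^0)=1$. The function $G=Q_d(z-tz^0)$ vanishes to order two at both points,
and at $t=0$ it equals $w^2$. This is a $0$-collision, and Lemmas \ref{compare}
and \ref{theta} are equalities for it. For $d=3$ the ring is the Segre product of
two polynomial rings in two variables, which has F-signature $2/3$ by \cite{Si}.
\end{example}

\begin{example}
Theorem \ref{main}\,(2) fails for surfaces. The $n$\,th Veronese subring of
$k[[u,v]]$ has F-signature $1/n$ by \cite{Si}, whereas $s(A_\infty^2)=0$. For
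$n\ge3$ this ring is not a hypersurface.
\end{example}

\begin{example}
The cone over a K\"ahler-Einstein cubic hypersurface has normalized volume
$3(d-2)^d$, and the cone over a K\"ahler-Einstein intersection of two quadrics has
normalized volume $4(d-2)^d$. So both cases of Lemma \ref{plane} are sharp.

The cone over the Grassmannian $\mathrm{Gr}(2,5)$ has $d=7$ and normalized volume
$5(d-2)^d$. It therefore has no line or plane as in that lemma. Its second
fundamental form consists of quadrics of rank four, which shows that a lower
bound on the rank is needed in the last proof.
\end{example}

\end{document}
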